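\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\bw}{\mathbf w}
\newcommand{\Erad}{E_{\mathrm{rad}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Large data scattering for axisymmetric gravity water waves}
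\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behavior of three-dimensional gravity waves on deep water, with no smallness assumption. We consider global finite energy solutions of bounded height which stay uniformly smooth outside some vertical cylinder, and which are axisymmetric or, more generally, have one bounded angular derivative. We prove that every such solution is the sum of a linear wave and a trapped part, which remains localized in space for all times. On time average, the trapped part divides its energy into horizontal kinetic, vertical kinetic and potential energy in the ratio $1:3:5$. This ratio cannot be sustained by a surface whose inclination stays below $30^\circ$. As a result, all such solutions with inclination below this threshold scatter in the energy space, however large their energy is.
\end{abstract}

\maketitle
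\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The water-wave equations}
When deep water is disturbed, rings of waves spread outwards and the fluid near the center returns to rest. This is well understood for small disturbances. Here we ask what can be proved for large ones.

The fluid is incompressible and irrotational, and fills the domain
\[
\Omega(t)=\{(x,y)\in\R^2\times\R:\ y<\eta(t,x)\}.
\]
Its velocity is $u=(u_h,u_v)=(\nabla\phi,\partial_y\phi)$, where the potential $\phi$ is harmonic and vanishes at infinity. The symbols $\nabla$ and $\dv$ refer to the horizontal variables unless they carry an index. We choose the unit of time so that the acceleration of gravity is $1$. With $P$ the pressure, the equations are
\begin{equation}\label{euler}
\begin{aligned}
&\partial_t\phi+\tfrac12|u|^2+P+y=0 &&\text{in }\Omega(t),\\
&\partial_t\eta=u_v-\nabla\eta\cdot u_h,\qquad P=0 &&\text{on }\{y=\eta\}.
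\end{aligned}
\end{equation}
We will use the following features of this problem.

\begin{itemize}
\item \textbf{Reduction to the surface.} Let $\psi=\phi|_{y=\eta}$ and $G(\eta)\psi=(u_v-\nabla\eta\cdot u_h)|_{y=\eta}$. Then \eqref{euler} is equivalent to Zakharov's system (see \cite{Zakharov,Lannes})
\begin{equation}\label{WW}
\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi+\eta+\frac12|\nabla\psi|^2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=0 .
\end{equation}
The Cauchy problem is locally well-posed for smooth data of any size \cite{Wu99,Lannes}.

\item \textbf{Energy.} The conserved energy is $E=E_h+E_v+E_p$, where
\begin{equation}\label{energies}
E_h=\frac12\int_{\Omega(t)}|u_h|^2,\qquad E_v=\frac12\int_{\Omega(t)}u_v^2,\qquad E_p=\frac12\int_{\R^2}\eta^2 .
\end{equation}

\item \textbf{Dispersion.} Set $\Lambda=|D|^{1/2}$ and $U=\eta+i\Lambda\psi$. The linearization of \eqref{WW} at rest is $\partial_tU+i\Lambda U=0$.

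\item \textbf{Rotations.} The flow commutes with rotations about the vertical axis, which are generated by $\Theta=x_1\partial_2-x_2\partial_1$. In particular, axisymmetric data give axisymmetric solutions.
\end{itemize}

By a \emph{global solution} we mean a solution with $U\in C([0,\infty);H^s(\R^2))$ for every $s$. No bound on these norms is implied. The potential is normalized by $\phi(t)\in L^6(\Omega(t))$, and correspondingly $\psi(t)\in L^4(\R^2)$.

\subsection{Morawetz estimates and scattering}
Morawetz introduced her inequality in \cite{Morawetz} for the nonlinear Klein--Gordon equation. Morawetz and Strauss \cite{MS} then used it to show that solutions of arbitrary size approach linear waves. For water waves, the first step of this program is due to Alazard, Ifrim and Tataru. They proved global in time Morawetz inequalities for two-dimensional gravity waves \cite{AIT1} and gravity-capillary waves \cite{AIT2}, assuming that the solution stays small in a norm at or near the scale invariant level. Our subject is the second step, scattering for large solutions. We work in three dimensions, since in two dimensions even small solutions need a logarithmic phase correction.

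The long time theory of three-dimensional gravity waves has so far been a small data theory. Global solutions for small localized data were constructed by Germain, Masmoudi and Shatah \cite{GMS}, who also proved scattering, and by Wu \cite{Wu11}. Zheng \cite{Zheng} weakened the localization assumption. Recently Ifrim, Pineau and Tataru \cite{IPT} removed it, and obtained global solutions with space-time bounds for data which are small in a critical Besov space.

The known results that bear on large waves are of two kinds. There are exact virial identities, due to Benjamin and Olver \cite{BO} and to Alazard and Zuily \cite{AZ}. There are also rigidity theorems for steady motions: after partial results of Craig \cite{Craig} and Hur \cite{Hur}, Lokharu and Nilsson \cite{LN} proved that there are no fully localized solitary gravity waves. We know of no earlier result which shows that a large water wave is asymptotically linear, or which separates its radiation from the rest of the solution.

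\subsection{Function spaces and hypotheses}
Let $S=\R^2\times(-\infty,0)$. The map $(x,z)\mapsto(x,z+\eta(t,x))$ from $S$ to $\Omega(t)$ preserves volume. We use it to regard the state of the fluid as the element
\[
\bw(t)=\big(u(t,x,z+\eta(t,x)),\,\eta(t,x)\big)
\quad\text{of}\quad \cE=L^2(S;\R^3)\times L^2(\R^2).
\]
The three energies \eqref{energies} become quadratic forms on $\cE$, and $E=\frac12\|\bw\|_{\cE}^2$. We write $\|\cdot\|_{\cE(>R)}$ when the integrals are restricted to $|(x,z)|>R$ and to $|x|>R$, respectively.

The formula $\cJ(\eta+i\Lambda\psi)=(\nabla_{x,z}e^{z|D|}\psi,\eta)$ defines a real-linear isometry $\cJ\colon L^2(\R^2;\mathbb C)\to\cE$. The \emph{linear wave} with datum $U_+\in L^2$, and its energy, are
\[
\bw_L(t)=\cJ\big(e^{-it\Lambda}U_+\big),\qquad \Erad=\tfrac12\|U_+\|_{L^2}^2 .
\]

Fix $k=300$. We assume that there are constants $M$ and $R_0$, as large as we please, such that for all $t\ge0$
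\begin{gather}
\|\eta\|_{L^\infty(\R^2)}+\|\eta\|_{C^{k+1}(|x|>R_0)}+\|u\|_{C^k(\Omega(t)\cap\{|x|>R_0\})}\le M,\tag{H1}\label{H1}\\
\|\Theta\eta\|_{H^1(|x|>R_0)}+\|\nabla_{x,y}\Theta\phi\|_{L^2(\Omega(t)\cap\{|x|>R_0\})}\le M.\tag{H2}\label{H2}
\end{gather}
Condition \eqref{H2} holds trivially for axisymmetric waves. Both conditions hold, for example, if the solution is axisymmetric and $U$ is bounded in $H^{k+4}$.

\subsection{The main results}

\begin{theorem}[Scattering for large waves]\label{T:scat}
Consider a global solution which satisfies \eqref{H1}, \eqref{H2} and
\begin{equation}\label{slope}
\limsup_{t\to\infty}\|\nabla\eta(t)\|_{L^\infty}<\frac1{\sqrt3}=\tan 30^\circ .
\end{equation}
Then there is $U_+\in L^2(\R^2)$ such that
\[
\lim_{t\to\infty}\Big(\|U(t)-e^{-it\Lambda}U_+\|_{L^2}+\|\bw(t)-\bw_L(t)\|_{\cE}\Big)=0 .
\]
\end{theorem}

This follows from two results which hold with no condition on the slope. The first one separates the radiation from the rest of the solution.

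\begin{theorem}[Radiation and trapped part]\label{T:res}
Consider a global solution which satisfies \eqref{H1} and \eqref{H2}. There is a unique linear wave $\bw_L$ such that $\bw_*=\bw-\bw_L$ satisfies
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_{t\ge0}\|\bw_*(t)\|_{\cE(>R)}=0 .
\end{equation}
The limit $E_*=\lim_{t\to\infty}\frac12\|\bw_*(t)\|_\cE^2$ exists, and $E=\Erad+E_*$.
\end{theorem}

The second one says that radiated and trapped energy obey different partition laws.

\begin{theorem}[Partition of the energy]\label{T:part}
In the setting of Theorem~\ref{T:res}, the following hold.
\begin{enumerate}
\item[(i)] As the length of the interval $J\subset[0,\infty)$ tends to infinity,
\begin{equation}\label{135}
\frac1{|J|}\int_J(E_h,E_v,E_p)\,dt\ \longrightarrow\ \frac{\Erad}4\,(1,1,2)+\frac{E_*}9\,(1,3,5).
\end{equation}
\item[(ii)] If $E_*>0$ and $L<1/\sqrt3$, then every sufficiently long time interval contains a time at which $\|\nabla\eta\|_{L^\infty}>L$.
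\end{enumerate}
\end{theorem}

By \eqref{135}, the mean potential energy exceeds the mean kinetic energy by exactly $E_*/9$. Thus \emph{a wave of any steepness which satisfies \eqref{H1} and \eqref{H2} scatters in $\cE$ if and only if its kinetic and potential energies are equal on average.}

When the solution is also uniformly smooth near the axis, the trapped part is asymptotically a solution in its own right.

\begin{corollary}\label{C:entire}
Assume \eqref{H2}, and assume that the bounds in \eqref{H1} hold with no restriction on $x$. Then every sequence $t_n\to\infty$ has a subsequence along which $\bw_*(t_n+t)\to\bw_\infty(t)$ in $\cE$ for all $t\in\R$. Here $\bw_\infty$ is the state of a classical solution of \eqref{WW} which is defined for all real times, has energy $E_*$, and has a precompact orbit in $\cE$. Moreover, either $E_*=0$ or $E_*\ge c(M)>0$.
\end{corollary}

Some comments on these statements are in order.

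\begin{remark}[Size and localization]
No norm is assumed to be small, and the energy is arbitrary. In the axisymmetric case no weighted norm is used. The value of $k$ is far from optimal.
\end{remark}

\begin{remark}[The region near the axis]
In $|x|\le R_0$, Theorems~\ref{T:res} and~\ref{T:part} require only a bound on the height. The slope, the curvature and the velocity may grow there at any rate. Theorem~\ref{T:scat} adds only the scale invariant bound \eqref{slope}, which is automatic for large $|x|$ by \eqref{slopedecay} below.
\end{remark}

\begin{remark}[What is not proved]
Like the inequalities in \cite{AIT1,AIT2}, our results concern global solutions which obey a priori bounds. We do not prove that given large data produce such a solution. We also do not know whether steep waves with $E_*>0$ exist. Theorem~\ref{T:res} and Corollary~\ref{C:entire} are therefore a weak form of soliton resolution, in the sense of Tao \cite{Tao04,Tao07}. Surface tension and finite depth are not covered.
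\end{remark}

\begin{remark}[The angular hypothesis]
Without \eqref{H2}, part of the energy could leave in a narrow beam governed by the hyperbolic cubic Schr\"odinger equation (see \cite{Totz}), which is $L^2$-critical. Hypothesis \eqref{H2} spreads the energy over circles, and this makes the far field subcritical.
\end{remark}

\subsection{Plan of the paper}
Section~\ref{s:identities} collects the identities that come from the balance of momentum. In Section~\ref{s:proofs} we use them to reduce all of our results to the existence of the radiation, Proposition~\ref{P:main}.

That proposition is proved in three steps. In Section~\ref{s:ext} we cut out the region near the axis and bound the cubic terms in a weighted $L^1$ space. The Dirichlet to Neumann operator is handled through an exact formula, since its power series is not available for large waves. In Section~\ref{s:nf} an explicit change of unknowns reduces the quadratic terms to a single Hessian determinant, which gains a factor $1/|x|$. In Section~\ref{s:waves} we test the equation against outgoing linear waves forward in time, and against incoming ones backward in time. This argument needs a source with more than $\frac14$ of a moment in $L^1$, and we obtain $\frac13$. Because of this margin the source only has to be bounded in time, so that neither smallness nor a bootstrap argument is needed.

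Several of these ideas have a history. The splitting into incoming and outgoing waves is due to Enss \cite{Enss}, and was applied to large solutions of nonlinear Schr\"odinger equations in \cite{Tao04,Tao07}. Normal forms \cite{Shatah} were combined with radial Strichartz estimates \cite{GW} for the Zakharov system of plasma physics by Guo and Nakanishi \cite{GN}, and also with a virial identity in \cite{GNW}. Our change of unknowns is a relative of the one of Creamer, Henyey, Schult and Wright \cite{CHSW}. Wu \cite{Wu11} found, in other variables, that the quadratic terms can be reduced to Jacobians.

\section{Momentum balance and virial identities}\label{s:identities}

From now on we consider a global solution which satisfies \eqref{H1} and \eqref{H2}. We may assume that $M\ge1$ and $R_0\ge2M$. Implicit constants may depend on $E$, $M$ and $R_0$, but never on $t$. We fix a smooth $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
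\[
\chi_R(x,y)=\chi(|x|/R)\,\chi(|y|/R),\qquad C_R=\{|x|\le R,\ |y|\le R\}.
\]

The first identity is a local form of the virial identities in \cite{BO,AZ}.

\begin{lemma}\label{L:virial}
Let $X=(X_h,X_v)\in C_c^\infty(\R^3;\R^3)$, let $d=\dv_{x,y}X$, and set $\mathcal I_X(t)=\int_{\Omega(t)}(u\cdot X+\phi\, d)$. Then
\[
\mathcal I_X'=\int_{\Omega(t)}\Big(\sum_{i,j=1}^3u_iu_j\partial_iX_j+\frac d2|u|^2+\phi\,u\cdot\nabla_{x,y}d\Big)
-\int_{\R^2}\eta\,(X_v-X_h\cdot\nabla\eta)|_{y=\eta}\,dx .
\]
\end{lemma}

\begin{proof}
Let $D_t=\partial_t+u\cdot\nabla_{x,y}$. By \eqref{euler} we have $D_tu=-\nabla_{x,y}(P+y)$ and $D_t\phi=\frac12|u|^2-P-y$. Hence $D_t(u\cdot X+\phi\,d)$ equals the first integrand above minus $\dv_{x,y}((P+y)X)$. Integrate over $\Omega(t)$, which is transported by a volume preserving flow, and use that $P=0$ on the surface.
\end{proof}

The second identity is of Rellich type; compare \cite{HP,AZ}.

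\begin{lemma}\label{L:rellich}
At each time, $\displaystyle E_v-E_h=\int_{\Omega(t)}u_v\,\nabla\eta\cdot u_h$.
\end{lemma}

\begin{proof}
Since $\phi$ is harmonic, $\partial_y(u_v^2-|u_h|^2)+2\dv(u_vu_h)=0$. Multiply by $(y-\eta)\chi_R$, which vanishes on the surface, and integrate by parts. The function $(y-\eta)\nabla_{x,y}\chi_R$ is bounded and vanishes on $C_R$, so its contribution tends to zero as $R\to\infty$.
\end{proof}

We also record two elementary lemmas.

\begin{lemma}\label{L:elem}
We have $\|\phi\|_{L^2(\Omega(t)\cap C_R)}\lesssim R$ for $R\ge M$. For $y\le-2M$ and $j\ge0$ we have $|\nabla_{x,y}^ju|\lesssim_j|y|^{-3/2-j}$.
\end{lemma}

\begin{proof}
The Sobolev inequality in the half space $\{y<-M\}$ bounds $\phi$ there in $L^6$. H\"older's inequality then gives the first claim in that half space. For $-M\le y<\eta$ we use
\[
|\phi(x,y)|\le|\phi(x,y-2M)|+(2M)^{1/2}\|u_v(x,\cdot)\|_{L^2}.
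\]
The second claim is the interior estimate for the harmonic function $u\in L^2$.
\end{proof}

\begin{lemma}\label{L:linear}
Let $\bw_L$ be a linear wave. As $t\to\infty$, it tends to zero in $L^2$ on every region $\{|x|\le R\}$. Moreover $E_h(\bw_L)=E_v(\bw_L)$, and $(E_h,E_v,E_p)(\bw_L(t))\to\frac14\Erad(1,1,2)$.
\end{lemma}

\begin{proof}
By density it suffices to prove the first claim for $\widehat U_+\in C_c^\infty(\R^2\setminus\{0\})$, where it follows from stationary phase. The identity $E_h=E_v$ follows from Plancherel's theorem. Finally,
\[
E_p(\bw_L(t))=\frac12\Erad+\frac14\Re\int e^{-2it|\xi|^{1/2}}\widehat U_+(\xi)\widehat U_+(-\xi)\,d\xi ,
\]
and the integral tends to zero by the Riemann--Lebesgue lemma. (All our Fourier transforms are unitary.)
\end{proof}

\section{Scattering and the partition of the energy}\label{s:proofs}

Here we deduce the results of the introduction from the following proposition, whose proof occupies the rest of the paper.

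\begin{proposition}\label{P:main}
There is a linear wave $\bw_L$ such that $\bw_*=\bw-\bw_L$ satisfies \eqref{tight}. In addition,
\begin{equation}\label{slopedecay}
|\nabla\eta(t,x)|\lesssim|x|^{-1/3}\qquad\text{for }|x|\ge2R_0 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:res}]
By \eqref{tight} and the local decay in Lemma~\ref{L:linear}, each component of $\bw_*(t)$ is asymptotically orthogonal to the same component of $\bw_L(t)$. Therefore
\begin{equation}\label{decouple}
E_j(\bw(t))=E_j(\bw_L(t))+E_j(\bw_*(t))+o(1)\quad\text{as }t\to\infty,\qquad j\in\{h,v,p\}.
\end{equation}
Summing over $j$ shows that $\frac12\|\bw_*(t)\|_\cE^2\to E-\Erad$. If two linear waves have the required property, then their difference satisfies \eqref{tight} and decays locally. Its norm is constant in time, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:part}]
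(i) Fix $\alpha,\beta\in\R$. We apply Lemma~\ref{L:virial} to $X=\chi_R\cdot(\alpha x,\beta y)$ with $R\ge2M$. On $C_R$ the bulk integrand equals
\[
\big(2\alpha+\tfrac12\beta\big)|u_h|^2+\big(\alpha+\tfrac32\beta\big)u_v^2 .
\]
On the surface we have $\chi_R=\chi(|x|/R)$. After an integration by parts, the surface integral is
\[
\int_{\R^2}\Big((\alpha+\beta)\chi_R+\frac\alpha2\,x\cdot\nabla\chi_R\Big)\eta^2\,dx .
\]
This leads us to the quadratic form
\[
\ell=\alpha\,(4E_h+2E_v-2E_p)+\beta\,(E_h+3E_v-2E_p).
\]
On the shell $C_{2R}\setminus C_R$, the first derivatives of $X$ are $O(1)$ and the second derivatives are $O(1/R)$. By Lemma~\ref{L:elem} and the energy bound, the contribution of the shell to $\mathcal I_X'$ is at most a constant times the $L^2$ norm of $(u,\eta)$ on the shell. In the variables $(x,z)$, the complement of $C_R$ lies in $\{|(x,z)|>R/2\}$. Also $\bw=\bw_*+o(1)$ in $L^2(|x|\le2R)$. Hence
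\[
\limsup_{t\to\infty}\big|\mathcal I_X'(t)-\ell(\bw_*(t))\big|\lesssim\sup_{t\ge0}\|\bw_*(t)\|_{\cE(>R/2)},
\]
with a constant independent of $R$. For fixed $R$ the function $\mathcal I_X$ is bounded, again by Lemma~\ref{L:elem}. We average over $J$, let $|J|\to\infty$, and then let $R\to\infty$. This shows that the average of $\ell(\bw_*)$ tends to zero.

Consequently any limit point $(a,b,c)$ of the averages of $(E_h,E_v,E_p)(\bw_*)$ solves
\[
4a+2b=2c,\qquad a+3b=2c,\qquad a+b+c=E_* .
\]
The only solution is $\frac19E_*(1,3,5)$. With \eqref{decouple} and Lemma~\ref{L:linear}, this gives \eqref{135}.

\smallskip
(ii) Suppose that $\|\nabla\eta\|_{L^\infty}\le L$ on intervals $J_n$ with $|J_n|\to\infty$. At these times $|\nabla\eta|\lesssim\jb x^{-1/3}$, by \eqref{slopedecay}. Write $u=u_L+u_*$ for the velocity components of $\bw=\bw_L+\bw_*$. By Lemma~\ref{L:linear}, $|\nabla\eta|\,u_L\to0$ in $L^2(S)$ as $t\to\infty$ in $\bigcup J_n$. Now Lemma~\ref{L:rellich}, \eqref{decouple} and the identity $E_h(\bw_L)=E_v(\bw_L)$ give, at these times,
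\[
E_v(\bw_*)-E_h(\bw_*)=\int_Su_{*,v}\,\nabla\eta\cdot u_{*,h}+o(1)\le2L\sqrt{E_v(\bw_*)E_h(\bw_*)}+o(1).
\]
We average over $J_n$, and use the Cauchy--Schwarz inequality and the proof of (i). In the limit,
\[
\frac29E_*\le2L\,\frac{\sqrt3}9E_* .
\]
So $L<1/\sqrt3$ forces $E_*=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:scat}]
By Theorem~\ref{T:part}(ii) we have $E_*=0$, that is, $\bw-\bw_L\to0$ in $\cE$. Write $e^{-it\Lambda}U_+=\eta_L+i\Lambda\psi_L$. It remains to show that $\Lambda(\psi-\psi_L)\to0$ in $L^2$.

The function $\varphi(x,z)=\phi(x,z+\eta)$ has gradient $u+(u_v\nabla\eta,0)$. For large $t$ we have $|\nabla\eta|\lesssim\jb x^{-1/3}$, so $u_v\nabla\eta\to0$ in $L^2(S)$. Hence $\nabla_{x,z}(\varphi-e^{z|D|}\psi_L)\to0$ in $L^2(S)$. By the Dirichlet principle, this norm controls $\|\Lambda(\psi-\psi_L)\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:entire}]
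The function $\partial_t\phi$ is harmonic, vanishes at infinity, and equals $-\eta-\frac12|u|^2$ on the surface. By the maximum principle and the Schauder estimates it is bounded in $C^3$. So is $\partial_t\eta$, and $\phi$ is locally bounded by Lemma~\ref{L:elem}. Along a subsequence, $(\eta,\varphi)(t_n+t)$ therefore converges in $C^2_{\mathrm{loc}}$ up to the boundary, locally uniformly in $t\in\R$. We may pass to the limit in Laplace's equation and in the time integrated form of \eqref{WW}.

Since $\bw_L$ decays locally and $\bw_*$ satisfies \eqref{tight}, we obtain $\bw_*(t_n+t)\to\bw_\infty(t)$ in $\cE$. Thus $\bw_\infty$ has energy $E_*$. Its orbit is bounded in $C^1$ and has uniformly small tails, so it is precompact.

If $E_*>0$, then by Theorem~\ref{T:part}(ii) and \eqref{slopedecay} there are arbitrarily large times at which $|\nabla\eta|>\frac12$ at some point of a fixed ball. As $\eta$ is bounded in $C^2$, the integral of $\frac12\eta^2$ over a slightly larger ball is then at least $c(M)>0$. Since $\eta_L\to0$ in $L^2$ on that ball, $E_*\ge c(M)$.
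\end{proof}

\section{The exterior problem}\label{s:ext}

\subsection{Removing the core}
We set
\[
\eta^e=\big(1-\chi(|x|/R_0)\big)\eta,\qquad \phi^e=(1-\chi_{2R_0})\phi,\qquad \psi^e=\big(1-\chi(|x|/2R_0)\big)\psi .
\]
The domains $\Omega$ and $\Omega^e=\{y<\eta^e\}$ coincide outside $C_{2R_0}$. Extended by zero, $\phi^e$ is thus a smooth function on $\Omega^e$ with trace $\psi^e$. Let $u^e=\nabla_{x,y}\phi^e$.

On $\Omega\cap(C_{4R_0}\setminus C_{2R_0})$ the potential $\phi$ is bounded, since its gradient and its $L^2$ norm are. Using \eqref{H1} and \eqref{H2} for $|x|>R_0$, and Lemma~\ref{L:elem} for $|x|\le R_0$ and $y\le-2R_0$, we find
\begin{equation}\label{extbounds}
\|\eta^e\|_{C^{k+1}\cap L^2}+\|u^e\|_{C^k\cap L^2(\Omega^e)}+\|\Theta\eta^e\|_{H^1}+\|\nabla_{x,y}\Theta\phi^e\|_{L^2(\Omega^e)}\lesssim1 .
\end{equation}

Let $\bw^e=(u^e(x,z+\eta^e),\eta^e)$. It equals $\bw$ for $|x|\ge4R_0$, and both velocities are $O(|z|^{-3/2})$ at large depth. Hence $\|\bw-\bw^e\|_{\cE(>R)}\lesssim1/R$ for large $R$. It is therefore enough to prove Proposition~\ref{P:main} for $\bw^e$ and $\eta^e$.

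\emph{For the rest of the paper we drop the superscript $e$.} Thus $U=\eta+i\Lambda\psi$ is formed from the truncated unknowns; it belongs to $C^1([0,\infty);H^s)$ for all $s$. We regard $u$ as a function on $S$, and we write $\varphi(x,z)=\phi(x,z+\eta)$. Then
\begin{gather}
\nabla\varphi=u_h+u_v\nabla\eta,\qquad \partial_z\varphi=u_v,\qquad
\dv u_h+\partial_z(u_v-\nabla\eta\cdot u_h)=f_0,\label{flat}\\
\partial_t\eta=(u_v-\nabla\eta\cdot u_h)|_{z=0}+e_0.\label{kin}
\end{gather}
The errors $f_0$ and $e_0$ come from the truncation. They are uniformly bounded, and supported in fixed bounded sets. We define $F$ and $N$ by
\begin{equation}\label{FN}
\partial_t\eta=|D|\psi+F,\qquad \partial_t\psi=-\eta-N .
\end{equation}
The functions $\partial_t\eta$, $\nabla\psi$ and $N$ are bounded in $C^k(\R^2)$, and by \eqref{WW}
\begin{equation}\label{Nformula}
N=\frac12|\nabla\psi|^2-\frac{(|D|\psi+F+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}\qquad\text{for }|x|\ge4R_0 .
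\end{equation}
Finally, $\Theta\psi=(\Theta\phi)|_{y=\eta}+u_v|_{z=0}\,\Theta\eta$, and the last product is bounded in $H^1$. Since $\Theta$ commutes with $\Lambda$, the trace theorem and \eqref{extbounds} give
\begin{equation}\label{Ubound}
\|U\|_{L^2}+\|\Theta U\|_{L^2}\lesssim1 .
\end{equation}

\subsection{Notations}
We use the weighted norms
\[
\|f\|_{L^p_a}=\|\jb x^af\|_{L^p(\R^2)},\qquad \|f\|_{W^{m,p}_a}=\sum_{|\gamma|\le m}\|\partial^\gamma f\|_{L^p_a}.
\]
For a function of time, $f\in W^{m,p}_a$ will mean that the norm is \emph{bounded uniformly for $t\ge0$}. Products are estimated by H\"older's inequality, and their weights add.

For $|a|<1$ the function $\jb x^{2a}$ is an $A_2$ weight on $\R^2$, and hence also on $\R^2_x\times\R_z$. The Riesz transforms of both spaces are therefore bounded on the corresponding weighted $L^2$ spaces \cite[Chapter~V]{Stein}. We write
\[
\cR=\nabla|D|^{-1},\qquad \zeta=\cR\eta .
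\]
In the linear theory, $\zeta$ is the horizontal displacement of the surface particles.

Choose a real $\vartheta\in C_c^\infty((\frac12,2))$ with $\sum_{\lambda\in2^\Z}\vartheta(\rho/\lambda)^2=1$ for $\rho>0$. Let $P_\lambda=\vartheta(|D|/\lambda)^2$ and $P_{\le1}=1-\sum_{\lambda\ge2}P_\lambda$. We fix
\[
\delta=\tfrac1{18},\qquad\text{so that}\qquad \tfrac12-3\delta=\tfrac13 .
\]
The large value of $k$ is used only in the next lemma, which trades a little weight for derivatives.

\begin{lemma}\label{L:interp}
Let $p\in\{1,2,\infty\}$ and $0\le a\le\frac12$. Suppose that $\|P_{\le1}f\|_{L^p_a}\lesssim1$, and that
\[
\|P_\lambda f\|_{L^p_a}\lesssim\lambda^2,\qquad\|P_\lambda f\|_{L^\infty}\lesssim\lambda^{2-k}\qquad\text{for }\lambda\ge2 .
\]
Then $f\in W^{3,p}_{a-\delta}$.
\end{lemma}

\begin{proof}
Let $r=\lambda^{6/\delta}=\lambda^{108}$. Using the first bound for $|x|>r$ and the second for $|x|\le r$, we get
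\[
\|P_\lambda f\|_{L^p_{a-\delta}}\lesssim r^{-\delta}\lambda^2+r^{5/2}\lambda^{2-k}\lesssim\lambda^{-4}.
\]
In these weighted spaces each derivative costs a factor $\lambda$ on $P_\lambda f$, and a constant on $P_{\le1}f$. Summing over $\lambda$ gives the claim.
\end{proof}

\subsection{Weighted bounds for the unknowns}

\begin{lemma}\label{L:basic}
The functions $\eta$, $\nabla\eta$, $\zeta$, $\nabla\psi$ and $|D|\psi$ belong to $W^{3,2}_{-\delta}\cap W^{3,\infty}_{1/2-\delta}$, and are bounded in $C^{k-1}$. In particular, \eqref{slopedecay} holds.
\end{lemma}

\begin{proof}
Let $f$ be a component of one of these functions. Then $f$ is obtained from $\Re U$ or $\Im U$ by a multiplier $m(D)$ whose symbol is smooth away from the origin and homogeneous of degree in $[0,1]$. The commutator $[\Theta,m(D)]$ is a multiplier of the same type. So \eqref{Ubound} gives
\[
\|P_\lambda f\|_{L^2}+\|\Theta P_\lambda f\|_{L^2}\lesssim\lambda\qquad(\lambda\ge2).
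\]
In polar coordinates we have Strauss's inequality \cite{Strauss},
\[
r\int_0^{2\pi}|g(r,\theta)|^2\,d\theta\le2\|g\|_{L^2}\|\nabla g\|_{L^2}.
\]
We apply it to $P_\lambda f$ and to $\Theta P_\lambda f$, and use the Sobolev embedding on the circle. This gives $|x|^{1/2}|P_\lambda f|\lesssim\lambda^{3/2}$. Together with Bernstein's inequality, it yields $\|P_\lambda f\|_{L^\infty_{1/2}}\lesssim\lambda^2$. The same bounds hold for $P_{\le1}f$, with $\lambda$ replaced by $1$.

Since $\eta$ is bounded in $C^{k+1}$ and $\nabla\psi$ in $C^k$, we also have $\|P_\lambda f\|_{L^\infty}\lesssim\lambda^{-k}$. This gives the $C^{k-1}$ bound, and Lemma~\ref{L:interp} applies with $(p,a)=(2,0)$ and $(\infty,\frac12)$.
\end{proof}

Next we compare $u$ with the velocity $u^0=\nabla_{x,z}e^{z|D|}\psi$ of the flat problem.

\begin{lemma}\label{L:u}
We have $\|\jb x^{1/2-\delta}(u-u^0)\|_{L^2(S)}\lesssim1$.
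\end{lemma}

\begin{proof}
By \eqref{flat},
\[
\Delta_{x,z}\varphi=\dv_{x,z}H,\qquad H=\Big(u_v\nabla\eta,\ \nabla\eta\cdot u_h+\int_{-\infty}^zf_0\,dz'\Big).
\]
Since $u$ is bounded in $L^2$ and $\nabla\eta\in L^\infty_{1/2-\delta}$, the field $\jb x^{1/2-\delta}H$ is bounded in $L^2(S)$.

The function $\varphi-e^{z|D|}\psi$ has finite Dirichlet integral and zero trace. Extend it and $H_h$ to $\R^3$ as odd functions of $z$, and $H_v$ as an even function. Its gradient is then $\nabla_{x,z}\Delta_{x,z}^{-1}\dv_{x,z}H$. This obeys the desired bound, by the weighted estimate for the Riesz transforms in $\R^3$. So does $u-\nabla_{x,z}\varphi=-(u_v\nabla\eta,0)$.
\end{proof}

\subsection{Weighted bounds for the nonlinear terms}
We write $F=F_2+F_3$ and $N=N_2+N_3$, where the quadratic parts are
\[
F_2=-\dv(\eta\nabla\psi)-|D|(\eta|D|\psi),\qquad N_2=\tfrac12|\nabla\psi|^2-\tfrac12(|D|\psi)^2 .
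\]

\begin{lemma}\label{L:FN}
We have $F,N\in W^{3,2}_{1/2-2\delta}$ and $F_3,N_3\in W^{3,1}_{1/3}$.
\end{lemma}

\begin{proof}
We first derive an exact formula for $F$. By \eqref{flat}, the field
\[
q=\nabla_{x,z}\varphi-(u_v\nabla\eta,\nabla\eta\cdot u_h)
\]
has divergence $f_0$. By \eqref{kin}, its normal trace is $\partial_t\eta-e_0$. For a Schwartz function $g$ and $\tilde g=e^{z|D|}g$, Green's formula gives
\[
\int_{\R^2}(\partial_t\eta-e_0)g=\int_S\big(q\cdot\nabla_{x,z}\tilde g+f_0\tilde g\big),\qquad
\int_{\R^2}g\,|D|\psi=\int_S\nabla_{x,z}\varphi\cdot\nabla_{x,z}\tilde g .
\]
Subtracting, we obtain $F=\cQ(u)+e$, where
\[
\cQ(u)=\int_{-\infty}^0e^{z|D|}\big[\dv(u_v\nabla\eta)-|D|(\nabla\eta\cdot u_h)\big]\,dz,\qquad
e=e_0+\int_{-\infty}^0e^{z|D|}f_0\,dz .
\]
The formula for the Poisson kernel shows that $|e|\lesssim\jb x^{-3}$.

The expression $\cQ(u^0)$ is bilinear in $(\eta,\psi)$. If these have frequencies $\xi_1,\xi_2$ and $\xi=\xi_1+\xi_2$, its symbol is
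\[
\frac{|\xi|\,\xi_1\cdot\xi_2-|\xi_2|\,\xi\cdot\xi_1}{|\xi|+|\xi_2|}=\xi\cdot\xi_2-|\xi||\xi_2| .
\]
Hence $\cQ(u^0)=F_2$ and $F_3=\cQ(u-u^0)+e$.

For every $\lambda\in2^\Z$, the kernels of $P_\lambda e^{z|D|}\nabla$ and $P_\lambda e^{z|D|}|D|$ are $O(\lambda^3e^{\lambda z/4}\jb{\lambda x}^{-4})$. Young's inequality in $x$ and the Cauchy--Schwarz inequality in $z$ give, for $0\le a<\frac12$,
\[
\|P_\lambda\cQ(v)\|_{L^p_a}\lesssim\lambda^{1/2}(1+\lambda^{-a})\,\big\|\jb x^a|\nabla\eta|\,|v|\big\|_{L^2_zL^p_x}.
\]
The right side is summable over $\lambda\le1$. By Lemmas~\ref{L:basic} and~\ref{L:u}, the last norm is bounded in the two cases
\[
v=u,\quad p=2,\quad a=\tfrac12-\delta\qquad\text{and}\qquad v=u-u^0,\quad p=1,\quad a=\tfrac12-2\delta .
\]
The functions $\eta$, $\partial_t\eta$, $\nabla\psi$ and $|D|\psi$ are bounded in $C^{k-1}$, so $P_\lambda F$ and $P_\lambda F_3$ are $O(\lambda^{2-k})$ in $L^\infty$ for $\lambda\ge2$. Lemma~\ref{L:interp} now gives the claims for $F$ and $F_3$.

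The functions $N$ and $N_3$ are bounded in $C^3$, so we only have to consider $|x|\ge4R_0$. There \eqref{Nformula} shows that $N_3$ is a sum of terms
\[
c\,g_1g_2g_3,\qquad c\,Fg_1,\qquad c\,F^2,
\]
where $c$ is bounded in $C^3$ and each $g_j$ is a component of a function from Lemma~\ref{L:basic}. All these terms lie in $W^{3,1}_{1/2-3\delta}$. Since $F$ is bounded in $C^3$, they also lie in $W^{3,2}_{1/2-2\delta}$, and so does $N_2$.
\end{proof}

\section{The normal form}\label{s:nf}

We have no weighted $L^1$ bound with a positive weight for $F_2$ and $N_2$, so these terms have to be removed. Define the bilinear operators
\begin{align*}
A(\eta,\eta')&=\tfrac14|D|\big(\eta\eta'+\cR\eta\cdot\cR\eta'\big)+\tfrac14\dv\big(\eta\,\cR\eta'+\eta'\,\cR\eta\big),\\
B(\eta,\psi)&=\tfrac12\big(\cR\eta\cdot\nabla\psi-\eta|D|\psi\big)+\tfrac12\cR\cdot\big((|D|\psi)\cR\eta-\eta\nabla\psi\big),
\end{align*}
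and the new unknowns
\[
\tilde\eta=\eta+A(\eta,\eta),\qquad\tilde\psi=\psi+B(\eta,\psi),\qquad\tilde U=\tilde\eta+i\Lambda\tilde\psi .
\]

\begin{lemma}\label{L:nf}
We have $\partial_t\tilde U+i\Lambda\tilde U=\cF$, where
\[
\cF=F_3+2A(\eta,F)+i\Lambda\big(B(F,\psi)-B(\eta,N)-N_3\big)+i\Lambda^{-1}\det\nabla\zeta .
\]
\end{lemma}

\begin{proof}
We use the relations $\cR|D|=\nabla$, $\cR\cdot\nabla=-|D|$ and $\dv\zeta=-|D|\eta$. Directly from the definitions,
\begin{equation}\label{id12}
2A(\eta,|D|\psi)-|D|B(\eta,\psi)=-F_2,\qquad B(|D|\psi,\psi)=N_2 .
\end{equation}
We also have
\begin{align*}
A(\eta,\eta)&=\tfrac12\dv(\eta\zeta)+\tfrac14|D|(\eta^2)+\tfrac14|D|\big(|\zeta|^2\big),\\
B(\eta,\eta)&=\tfrac12\dv(\eta\zeta)+\tfrac14|D|(\eta^2)-\tfrac12\cR\cdot(\zeta\dv\zeta).
\end{align*}
Since $\zeta$ is curl free, $\frac12\nabla|\zeta|^2=(\zeta\cdot\nabla)\zeta$. Therefore
\begin{equation}\label{id3}
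|D|\big(A(\eta,\eta)-B(\eta,\eta)\big)=\tfrac12\dv\big(\zeta\dv\zeta-(\zeta\cdot\nabla)\zeta\big)=\det\nabla\zeta .
\end{equation}
From \eqref{FN}, \eqref{id12} and \eqref{id3} we obtain
\begin{align*}
\partial_t\tilde\eta-|D|\tilde\psi&=F_3+2A(\eta,F),\\
\partial_t\tilde\psi+\tilde\eta&=|D|^{-1}\det\nabla\zeta-N_3+B(F,\psi)-B(\eta,N).
\end{align*}
Add the first equation to $i\Lambda$ times the second.
\end{proof}

Let $Q_\lambda=P_{\lambda/2}+P_\lambda+P_{2\lambda}$. Its symbol is $1$ for $\lambda/2\le|\xi|\le2\lambda$.

\begin{proposition}\label{P:source}
The set $\{\tilde U(t)-U(t):t\ge0\}$ is precompact in $L^2$. For all $\lambda\in2^\Z$ and $t\ge0$,
\begin{equation}\label{source}
\big\|\jb{\lambda x}^{1/3}Q_\lambda\cF(t)\big\|_{L^1}\lesssim\min(1,\lambda^{-1}).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{L:basic}, the products which appear in $A(\eta,\eta)$ and $B(\eta,\psi)$ are bounded in $W^{3,2}_{1/2-2\delta}$. This space embeds compactly in $H^1$, which proves the first claim.

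Let $m$ be a symbol which is smooth away from the origin and homogeneous of degree $\nu$. By scaling, $m(D)Q_\lambda$ has norm $O(\lambda^\nu)$ on $L^1(\jb{\lambda x}^a\,dx)$ for each $a\ge0$. Hence, for any integer $j\ge0$,
\begin{equation}\label{mult}
\big\|\jb{\lambda x}^{1/3}m(D)Q_\lambda g\big\|_{L^1}\lesssim
\begin{cases}
\lambda^\nu\,\|g\|_{L^1_{1/3}},&\lambda\le1,\\[2pt]
\lambda^{\nu+\frac13-j}\,\|g\|_{W^{j,1}_{1/3}},&\lambda\ge1 .
\end{cases}
\end{equation}

\emph{The cubic terms.} Lemma~\ref{L:FN} and the weighted bounds for $\cR$ give
\[
F,\ \cR F\in W^{3,2}_{1/2-2\delta},\qquad \nabla N,\ |D|N\in W^{2,2}_{1/2-2\delta}.
\]
In $\cF$ these are multiplied by functions in $W^{3,2}_{-\delta}$. Thus $F_3+2A(\eta,F)$ is a sum of terms $m(D)g$ with $\nu\in\{0,1\}$ and $g\in W^{3,1}_{1/3}$. Likewise $\Lambda(B(F,\psi)-B(\eta,N)-N_3)$ is a sum of such terms with $\nu=\frac12$ and $g\in W^{2,1}_{1/3}$. In all cases $\nu\ge0$ and $\nu+\frac13-j\le-\frac76$, so \eqref{mult} gives \eqref{source}.

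\emph{The determinant.} In polar coordinates,
\[
\det\nabla\zeta=\frac1r\big(\partial_r\zeta_1\,\Theta\zeta_2-\partial_r\zeta_2\,\Theta\zeta_1\big).
\]
We have $\Theta\zeta\in L^2$ by \eqref{Ubound}, and $\nabla\zeta\in L^2_{-\delta}\cap L^\infty$ by Lemma~\ref{L:basic}. Hence $\det\nabla\zeta\in L^1_{1-\delta}$. The determinant is also bounded in $C^{k-2}$, so Lemma~\ref{L:interp} places it in $W^{3,1}_{1/3}$. By \eqref{mult}, this settles the case $\lambda\ge1$.

For $\lambda\le1$ we use that, since $\zeta$ is curl free,
\[
\det\nabla\zeta=\partial_1\partial_2(\zeta_1\zeta_2)-\tfrac12\partial_1^2(\zeta_2^2)-\tfrac12\partial_2^2(\zeta_1^2).
\]
As $\zeta\in L^2$, we have the two bounds
\[
\|Q_\lambda\Lambda^{-1}\det\nabla\zeta\|_{L^1}\lesssim\lambda^{3/2},\qquad
\big\|\jb{\lambda x}^{2/3}Q_\lambda\Lambda^{-1}\det\nabla\zeta\big\|_{L^1}\lesssim\lambda^{-1/2}.
\]
By the Cauchy--Schwarz inequality, the norm with weight $\jb{\lambda x}^{1/3}$ is $O(\lambda^{1/2})$.
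\end{proof}

\section{Outgoing and incoming waves}\label{s:waves}

\subsection{A phase space decomposition}
For $n\in\Z$ let $\Pi_n$ be the orthogonal projection of $L^2(\R^2)$ onto the functions of the form $g(r)e^{in\theta}$. For $h=h(s)\in L^2(\R)$ we define $T_{n,\lambda}h\in L^2(\R^2)$ by
\[
\widehat{T_{n,1}h}(\rho\cos\omega,\rho\sin\omega)=\frac{\vartheta(\rho)}{\sqrt{2\pi\rho}}\,e^{in\omega}\,\widehat h(\rho),\qquad
(T_{n,\lambda}h)(x)=\lambda\,(T_{n,1}h)(\lambda x).
\]
By Plancherel's theorem,
\begin{equation}\label{TT}
T_{n,\lambda}T_{n,\lambda}^*=P_\lambda\Pi_n,\qquad\sum_{n,\lambda}T_{n,\lambda}T_{n,\lambda}^*=1 .
\end{equation}
For each $R$, the operator $T_{n,\lambda}\mathbf 1_{|s|\le R}$ is Hilbert--Schmidt. The variable $s$ is a signed distance to the axis, in units of $1/\lambda$. It is positive for outgoing waves and negative for incoming ones.

\begin{lemma}\label{L:out}
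Let $R\ge0$, and let $h$ be supported in $\{\pm s\ge R\}$. Then
\begin{equation}\label{out}
\int_0^\infty\big\|\jb{\lambda x}^{-1/3}e^{\mp it\Lambda}T_{n,\lambda}h\big\|_{L^\infty}\,dt\le C_n\,\lambda^{1/2}\jb R^{-1/12}\|h\|_{L^2}.
\end{equation}
Moreover, for every $g\in L^2(\R^2)$,
\begin{equation}\label{noin}
\lim_{t\to+\infty}\big\|\mathbf 1_{s\le0}\,T_{n,\lambda}^*e^{-it\Lambda}g\big\|_{L^2}=0 .
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. The two signs are treated in the same way, and we take the upper one. Constants in this proof depend on $n$. With $J_n$ the Bessel function, $w(t)=e^{-it\Lambda}T_{n,1}h$ is given by
\[
w(t,x)=c_ne^{in\theta}\int_0^\infty e^{-it\sqrt\rho}J_n(r\rho)\,\vartheta(\rho)\sqrt\rho\ \widehat h(\rho)\,d\rho .
\]

\emph{Dispersion in the radial direction.} We claim that
\begin{equation}\label{L4}
\big\|\jb x^{1/2}w\big\|_{L^4_tL^\infty_x}\lesssim\|h\|_{L^2}.
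\end{equation}
By the asymptotics of the Bessel functions,
\[
\jb r^{1/2}J_n(r\rho)=e^{ir\rho}a_+(r,\rho)+e^{-ir\rho}a_-(r,\rho),
\]
where $a_\pm$ and $\partial_\rho a_\pm$ are bounded for $r\ge0$ and $\frac12\le\rho\le2$. Compose the map $h\mapsto\jb x^{1/2}w$ with its adjoint. The kernel of the resulting operator on space-time is a sum of four integrals
\[
\int e^{i(\pm r\pm r')\rho-i(t-t')\sqrt\rho}\,b(\rho)\,d\rho ,
\]
where $b$ is supported in $[\frac12,2]$ and bounded in $C^1$, uniformly in $x$ and $x'$. By van der Corput's lemma \cite[Chapter~VIII]{Stein}, the kernel is $O(|t-t'|^{-1/2})$. The Hardy--Littlewood--Sobolev inequality shows that this operator maps $L^{4/3}_tL^1_x$ to $L^4_tL^\infty_x$, which proves \eqref{L4}.

\emph{Propagation.} Write $w(t,x)=\int K(t,x,s)h(s)\,ds$. Then $K$ is an integral in $\xi$, with a fixed smooth amplitude supported in $\frac12\le|\xi|\le2$ and with phase $x\cdot\xi-s|\xi|-t|\xi|^{1/2}$. Let $t\ge0$, $s\ge R$ and $|x|\le(R+t)/6$. The radial derivative of the phase has modulus at least $(s+t)/6$, and its higher radial derivatives are $O(t)$. Three integrations by parts give $|K|\lesssim\jb{s+t}^{-3}$. Hence
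\[
|w(t,x)|\lesssim\jb{R+t}^{-5/2}\|h\|_{L^2}\qquad\text{for }|x|\le(R+t)/6 .
\]
It follows that
\[
\big\|\jb x^{-1/3}w(t)\big\|_{L^\infty}\lesssim\jb{R+t}^{-5/6}\big\|\jb x^{1/2}w(t)\big\|_{L^\infty}+\jb{R+t}^{-5/2}\|h\|_{L^2}.
\]
The norm of $\jb{R+t}^{-5/6}$ in $L^{4/3}(0,\infty)$ is $O(\jb R^{-1/12})$. So \eqref{out} follows from \eqref{L4} and H\"older's inequality.

By density it is enough to prove \eqref{noin} for Schwartz $g$. In that case
\[
(T_{n,1}^*e^{-it\Lambda}g)(s)=\int e^{is\rho-it\sqrt\rho}\,b(\rho)\,d\rho
\]
for some $b\in C_c^\infty((\frac12,2))$. For $s\le0\le t$ the phase is not stationary, and the integral is $O(\jb{|s|+t}^{-2})$.
\end{proof}

\subsection{Compactness modulo a linear wave}

\begin{proposition}\label{P:compact}
There is $U_+\in L^2$ such that $\{U(t)-e^{-it\Lambda}U_+:t\ge0\}$ is precompact in $L^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the radiation.} Let $\widehat g$ be smooth and supported in $\lambda/2\le|\xi|\le2\lambda$. By stationary phase, $e^{-it\Lambda}g$ is $O(\jb t^{-1})$, and it decays rapidly in time in a cone $|x|\le ct$. Thus $\jb{\lambda x}^{-1/3}e^{-it\Lambda}g=O(\jb t^{-4/3})$, with a constant depending on $g$. By Lemma~\ref{L:nf} and \eqref{source},
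\[
\frac d{dt}\big(\tilde U(t),e^{-it\Lambda}g\big)_{L^2}=\big(Q_\lambda\cF(t),e^{-it\Lambda}g\big)_{L^2}
\]
is integrable on $[0,\infty)$. Such functions $g$ span a dense subspace, and $\tilde U$ is bounded in $L^2$. Hence $e^{it\Lambda}\tilde U(t)$ has a weak limit $U_+$. Set
\[
Z(t)=\tilde U(t)-e^{-it\Lambda}U_+ .
\]
Then $Z$ is bounded and continuous in $L^2$, it solves $\partial_tZ+i\Lambda Z=\cF$, and $e^{it\Lambda}Z(t)\rightharpoonup0$. By Proposition~\ref{P:source} it suffices to show that the orbit of $Z$ is precompact.

\smallskip
\emph{Step 2: the outgoing and incoming parts.} For $g=T_{n,\lambda}h$ and $\tau\ge-t$ we have
\[
\big(Z(t+\tau),e^{-i\tau\Lambda}g\big)_{L^2}-\big(Z(t),g\big)_{L^2}=\int_0^\tau\big(Q_\lambda\cF(t+\sigma),e^{-i\sigma\Lambda}g\big)_{L^2}\,d\sigma .
\]
We estimate the right side by \eqref{source} and \eqref{out}. Put $\epsilon_\lambda=\min(\lambda^{1/2},\lambda^{-1/2})$.

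If $h$ is supported in $\{s\ge R\}$, we let $\tau\to+\infty$. The first term tends to zero by Step~1, and by duality
\begin{equation}\label{Zout}
\big\|\mathbf 1_{s\ge R}\,T_{n,\lambda}^*Z(t)\big\|_{L^2}\lesssim C_n\epsilon_\lambda\jb R^{-1/12}.
\end{equation}
If $h$ is supported in $\{s\le-R\}$, we take $\tau=-t$ and obtain
\begin{equation}\label{Zin}
\big\|\mathbf 1_{s\le-R}\,T_{n,\lambda}^*\big(Z(t)-e^{-it\Lambda}Z(0)\big)\big\|_{L^2}\lesssim C_n\epsilon_\lambda\jb R^{-1/12}.
\end{equation}
Both bounds hold for all $t\ge0$ and $R\ge0$.

\smallskip
\emph{Step 3: reduction to finitely many $(n,\lambda)$.} By \eqref{Ubound} and the precompactness of $\tilde U-U$, the sum $\sum_{|n|>n_0}\|\Pi_nZ(t)\|_{L^2}^2$ tends to zero as $n_0\to\infty$, uniformly in $t$.

Now fix $n$ and take $R=0$ in \eqref{Zout} and \eqref{Zin}. By \eqref{TT}, the norm of $T_{n,\lambda}^*e^{-it\Lambda}Z(0)$ does not depend on $t$. Therefore
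\[
\|T_{n,\lambda}^*Z(t)\|_{L^2}\lesssim C_n\epsilon_\lambda+\|T_{n,\lambda}^*Z(0)\|_{L^2}.
\]
The right side is square summable in $\lambda$ and independent of $t$. So $Z(t)$ is approximated in $L^2$, uniformly in $t$, by finite sums of the terms $T_{n,\lambda}T_{n,\lambda}^*Z(t)$.

\smallskip
\emph{Step 4: a single pair $(n,\lambda)$.} By \eqref{Zout}, \eqref{Zin} and \eqref{noin},
\[
\limsup_{t\to\infty}\big\|\mathbf 1_{|s|\ge R}\,T_{n,\lambda}^*Z(t)\big\|_{L^2}\lesssim C_n\jb R^{-1/12}.
\]
Recall that $T_{n,\lambda}\mathbf 1_{|s|\le R}$ is compact. Hence, for every $\varepsilon>0$, there is a compact set whose $\varepsilon$-neighborhood contains $T_{n,\lambda}T_{n,\lambda}^*Z(t)$ for all large $t$. On bounded time intervals the orbit is compact by continuity. So the orbit of $T_{n,\lambda}T_{n,\lambda}^*Z$ is totally bounded, and by Step~3 so is the orbit of $Z$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:main}}
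The bound \eqref{slopedecay} was proved in Lemma~\ref{L:basic}. Let $\bw_L$ be the linear wave whose datum $U_+$ is given by Proposition~\ref{P:compact}. For the truncated state we have
\[
(u,\eta)-\bw_L=\cJ\big(U-e^{-it\Lambda}U_+\big)+(u-u^0,0).
\]
The first term stays in a compact subset of $\cE$, so it satisfies \eqref{tight}.

For the second term, Lemma~\ref{L:u} shows that the $L^2$ norm on $\{|x|>R'\}$ tends to zero as $R'\to\infty$, uniformly in $t$. At large depth $|u|+|u^0|\lesssim|z|^{-3/2}$, by the interior estimate for harmonic functions. So for large $R$ the $L^2$ norm on $\{|x|\le R',\ z<-R\}$ is $O(R'/R)$. Taking $R'=\sqrt R$ shows that this term satisfies \eqref{tight} as well.

As explained at the start of Section~\ref{s:ext}, the same conclusion then holds for the original solution. \qed

\end{document}
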